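# Sharp moduli of unrectifiability for normal currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schioppa constructed simple normal currents, in metric and in Euclidean spaces, whose supports contain no piece of a Lipschitz surface. We determine how far "Lipschitz" can be weakened. In doubling spaces the exact threshold is the Osgood condition. In Euclidean space, graphs with modulus $r\log^p(1/r)$ can be excluded if and only if $p\le 1/2$. The extremal $k$-currents can be chosen with supports of Hausdorff dimension $k$, and they are dense among all normal $k$-currents in $\mathbb R^n$ when $2\le k\le n-2$. We also find the sharp logarithmic smoothness of the orientation that forces a decomposition into rectifiable currents.

## 1. Introduction

All currents have real coefficients and compact support. We write $\mathbf M$ for mass, $\mathbf F$ for the flat norm, $\mathbf N(T)=\mathbf M(T)+\mathbf M(\partial T)$, and $|E|$ for Lebesgue measure. A current $T=\vec T\,\|T\|$ is *simple* if $\vec T$ is almost everywhere a simple $k$-vector.

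### Previous results

Normal $k$-currents in $\mathbb R^n$ are superpositions of rectifiable currents when $k=1$ or $k=n-1$; see [Sm, AM]. Morgan asked about the other dimensions. The strongest negative results are Schioppa's.

* For each $k\ge2$ there is a nonzero simple normal metric $k$-current whose support $X_\infty$ is purely 2-unrectifiable, has Nagata and topological dimension $k$, and satisfies a $(1,1)$-Poincaré inequality [S1].
* There is a nonzero simple normal $k$-current in $\mathbb R^{k+2}$ with purely 2-unrectifiable support [S2].

These examples inspired the recent disproof of the flat chain conjecture [ABMT], which also works by excluding Lipschitz graphs.

In the positive direction, normal currents tangent to an involutive $C^1$ distribution are locally foliated by integral currents [AM]. The abstract [Ab] announces a decomposition of the mass of a general normal current into Hölder graphs, conditional on the existence of a Hölder transport operator.

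### Definitions

A *modulus* is a continuous, strictly increasing function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$, such that $L(r)=\varphi(r)/r$ is nonincreasing and at least $1$. The main examples are
$$\varphi_p(r)=r\log^p(e+1/r),\qquad 0\le p\le2 .$$

Let $\pi:X\to\mathbb R^d$ be Lipschitz.

* A *$\varphi$-graph over $\pi$*, with constant $\Lambda\ge1$, is a compact set $\Gamma\subset X$ such that $d(z,z')\le\Lambda\varphi(|\pi z-\pi z'|)$ for all $z,z'\in\Gamma$.
* A compact set $K$ is *$\varphi$-thin over $\pi$* if $|\pi\Gamma|=0$ for every $\varphi$-graph $\Gamma\subset K$.
* A finite measure $\nu$ is *$\varphi$-representable over $\pi$* if $\nu=\int\nu_t\,dP(t)$ for a probability measure $P$ and a measurable family of finite measures $\nu_t$, each concentrated on countably many $\varphi$-graphs and satisfying $\pi_\#\nu_t\ll\mathcal L^d$.

A representable measure vanishes on thin sets. Representability is preserved by integrable densities and by countable sums of finite total mass.

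A compact subset of $\mathbb R^n$ that is $\varphi$-thin over every coordinate 2-plane is purely 2-unrectifiable. Indeed, a $C^1$ surface is locally a Lipschitz graph over such a plane.

### New results

The first theorem strengthens the main theorem of [S1], keeps all its other conclusions, and is optimal.

**Theorem A.**

(a) *Let $X_\infty$ be the space of [S1, §4], built over $[0,1]^k$ with the coordinate 2-planes used cyclically. If $\int_0^1dr/\varphi(r)=\infty$, then $X_\infty$ is $\varphi$-thin over each pair of coordinates.*

(b) *Suppose $\int_0^1dr/\varphi(r)<\infty$. Let $T$ be a normal $k$-current in a compact doubling space $X$, and let $\pi:X\to\mathbb R^k$ be Lipschitz. Then $|T\llcorner d\pi|$ is $\varphi$-representable over $\pi$.*

The next two theorems do the same for [S2]. The threshold is different.

**Theorem B.** *Let $2\le k\le n-2$ and suppose*
$$\int_0^1\frac{r\,dr}{\varphi(r)^2}=\infty. \tag{1}$$
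*Let $\mathscr L$ be a countable family of linear surjections $\mathbb R^n\to\mathbb R^2$ containing the coordinate projections. For every normal $k$-current $T_0$ in $\mathbb R^n$ and every $\varepsilon>0$ there is a simple normal $k$-current $T$ such that:*

1. *$\operatorname{spt}T$ is $\varphi$-thin over every $\ell\in\mathscr L$, and hence purely 2-unrectifiable;*
2. *$\dim_H\operatorname{spt}T\le k$;*
3. *$\mathbf F(T-T_0)<\varepsilon$, $\mathbf N(T)<\mathbf N(T_0)+\varepsilon$, and $\operatorname{spt}T$ lies within distance $\varepsilon$ of $\operatorname{spt}T_0$.*

*If $T_0$ is a polyhedral cycle, one can take $\partial T=0$.*

If $T_0\ne0$ and $\varepsilon$ is small, then $T\neq0$. The dimension is then exactly $k$, since $\|T\|\ll\mathcal H^k$.

**Theorem C.** *Let $1\le k<n$ and suppose*
$$\int_0^{1/10}\frac{r\log\log(1/r)}{\varphi(r)^2}\,dr<\infty. \tag{2}$$
*For every normal $k$-current $T$ in $\mathbb R^n$ and every coordinate projection $\pi:\mathbb R^n\to\mathbb R^k$, the measure $|T\llcorner d\pi|$ is $\varphi$-representable over $\pi$.*

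Since $\|T\|\ll\sum_\pi|T\llcorner d\pi|$, this decomposes the whole mass measure. In particular, it gives an unconditional decomposition into graphs that are Hölder with every exponent below $1$.

By Fubini's theorem, a graph over a positive-measure subset of a coordinate $k$-plane, $k\ge2$, contains a graph over a positive-measure subset of a coordinate 2-plane. Theorems B and C therefore give the following.

**Corollary.** *Let $2\le k\le n-2$. A nonzero normal $k$-current in $\mathbb R^n$ whose support is $\varphi_p$-thin over all coordinate 2-planes exists if and only if $p\le1/2$.*

Finally, say that $T$ has *logarithmic smoothness $q$* if for every small $r$ there is a $(1/r)$-Lipschitz $k$-vector field $\xi_r$ with
$$\|\vec T-\xi_r\|_{L^2(\|T\|)}\le C\log^{-q}(1/r).$$
A Hölder continuous orientation has this property for every $q$.

**Theorem D.**

(a) *Let $T$ be a simple normal $k$-current in $\mathbb R^n$, $1\le k<n$, with logarithmic smoothness $q>1/2$. Then $T=\int R_t\,dP(t)$ and $\|T\|=\int\|R_t\|\,dP(t)$ for rectifiable currents $R_t$ with real multiplicities.*

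(b) *For $2\le k\le n-2$ there is a simple normal $k$-current in $\mathbb R^n$ with logarithmic smoothness $1/2$ that is not an integral of rectifiable currents with integrable masses.*

For general moduli, a $\log\log$ gap remains between (1) and (2). We make no claim about the Nagata dimension of the Euclidean examples.

**Sources of ideas.** Doubled rings, holes forced by monodromy, and amplitudes in $\ell^2\setminus\ell^1$ come from [S1, S2]; Schioppa credits Kleiner with a share in the original examples. The sampling in §4 and the random grids in §5 adapt rounding methods from theoretical computer science [KT, Ch]. The use of bounded variation of slices follows [AK].

## 2. A monodromy estimate

Fix an odd integer $\beta\ge5$ and put $r_j=\beta^{-j}$. A *level-$j$ square* is a square of the grid $r_j\mathbb Z^2$. For such a square $Q$ with centre $c_Q$, put $t_Q(x)=|x-c_Q|_\infty/r_{j+1}$ and
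$$A_Q=\{\tfrac12\le t_Q\le\tfrac32\},\qquad R_Q=\{\tfrac58<t_Q<\tfrac{11}8\}.$$
The ring $A_Q$ is a union of eight level-$(j+1)$ squares. The curves $\{t_Q=t\}$ with $3/4\le t\le5/4$ are the *level-$j$ loops*.

**Lemma 1.** *Let $E\subset[0,1]^2$ be compact and let $I$ be a set of levels. Let $0<h_j\le r_{j+1}/8$ for $j\in I$, with $h_{j'}\le h_j/2$ whenever $j'>j$.*

*Suppose that for every $j\in I$ and every level-$j$ square $Q\subset[0,1]^2$ we have a metric space $Y$, a covering $Y\to R_Q$ whose connected components are double covers, a section $s:E\cap R_Q\to Y$, and numbers $a,S>0$ such that:*

* *distinct points of a fibre are at distance at least $a$;*
* *lifts of unit-speed segments are $S$-Lipschitz;*
* *$d(s(x),s(x'))<a-2Sh_j$ whenever $|x-x'|<2h_j$.*

*Then $|E|\le C_\beta G^{-1/2}$, where $G=\sum_{j\in I}h_j/r_{j+1}$.*

*Proof.* We may assume that $I$ is finite and $G\ge1$.

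Every level-$j$ loop $\sigma$ contains a point at distance at least $h_j$ from $E$. Suppose not. For $y\in\sigma$ choose $x\in E$ with $|x-y|<h_j$, and lift the segment $[x,y]\subset R_Q$ starting at $s(x)$. Two choices of $x$ give endpoints in the same fibre at distance less than $a$, hence the same endpoint. One $x$ works for all nearby $y$, so we obtain a continuous section over $\sigma$. This is impossible, since $\sigma$ generates $\pi_1(R_Q)$.

The sets
$$D_j=\{x\in[0,1]^2:\ h_j/2<\operatorname{dist}(x,E)<h_j\}$$
are pairwise disjoint. A level-$j$ loop that meets $E$ has length at least $h_j/2$ in $D_j$, and total length at most $10r_{j+1}$.

Put $g_j=h_j/r_{j+1}$. Let $B_j$ be the union, over level-$j$ squares $Q$, of the level-$(j+2)$ squares centred at $c_Q+(r_{j+1},0)$. This set is covered by level-$j$ loops. Integrating over the loops gives $g_j|E\cap B_j|\le20|D_j|$. Hence
$$\int_E\sum_jg_j1_{B_j}\le20 .$$

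On the unit square, $1_{B_j}$ has mean $\beta^{-4}$ and depends only on the base-$\beta$ digits in positions $j+1$ and $j+2$. So $\sum g_j1_{B_j}$ has mean $\beta^{-4}G$ and variance at most $3\sum g_j^2\le3G$. Therefore $\beta^{-4}G|E|\le20+\sqrt{3G}$. ∎

**Proof of Theorem A(a).** Take $\beta=5$ and let $\pi:X_\infty\to[0,1]^2$ be a pair of coordinates. Let $I$ be the arithmetic progression of steps at which this pair is used.

As shown in the proof of unrectifiability in [S1, §4], $\pi$ factors through 1-Lipschitz maps $X_\infty\to Z_j$. Here the $Z_j$ are square complexes with their length metrics, and $Z_0=[0,1]^2$. For $j\notin I$, the complex $Z_{j+1}$ is a subdivision of $Z_j$. For $j\in I$, the ring in every level-$j$ square of $Z_j$ is replaced by its connected double cover, and the two lifts of each boundary point of the ring are identified.

For $j\in I$ let $Y\subset Z_{j+1}$ be the preimage of $R_Q$. A path joining distinct points of a fibre projects to a loop that either leaves the interior of $A_Q$ or is noncontractible there. So we may take $a=r_{j+1}/8$ and $S=1$.

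Let $\Gamma\subset X_\infty$ be a $\varphi$-graph with constant $\Lambda$. Its image in $Z_{j+1}$ gives a section over $E=\pi\Gamma$. Define $h_j$, for all $j$, by $\Lambda\varphi(2h_j)=r_{j+1}/32$. Then
$$\frac{h_j}{r_{j+1}}=\frac1{64\Lambda L(2h_j)}$$
is nonincreasing, and the hypotheses of Lemma 1 hold. Moreover,
$$\int_{2h_{j+1}}^{2h_j}\frac{dr}{\varphi(r)}\le320\Lambda\,\frac{h_j}{r_{j+1}} .$$
Thus $\sum h_j/r_{j+1}$ diverges. By monotonicity it also diverges along $I$, so $|E|=0$. ∎

## 3. Euclidean examples

### A multivalued function

From now on $\beta=101$. The curve $|x|_\infty=1$ and the two diagonals cut the ring $A=\{1/2\le|x|_\infty\le3/2\}$ into eight trapezoids. Cut each trapezoid into two triangles.

On the connected double cover of $A$ define a complex-valued function $U$, affine on each triangle. It vanishes at the vertices above $\partial A$. At the eight consecutive vertices above the corners of $\{|x|_\infty=1\}$ it takes the values $e^{i\pi t/4}$, $t=0,\dots,7$.

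The deck transformation sends $U$ to $-U$. The nonzero vertex values of a triangle make an angle of at most $\pi/4$, so
$$\operatorname{dist}_\infty(x,\partial A)\le|U(x)|\le1 .$$

Let $I$ be a set of positive integers and let $(\delta_j)_{j\in I}$ be nonincreasing in $(0,1]$. Put $a_j=\delta_jr_{j+1}$. Define a $\mathbb Z^2$-periodic two-valued function by
$$\pm w_j(x)=\pm a_j\,U\big((x-c_Q)/r_{j+1}\big)$$
on each level-$j$ ring $A_Q$, and by $0$ elsewhere. Its continuous branches along segments are $C\delta_j$-Lipschitz. Let
$$W(x)=\Big\{\sum_{j\in I}\pm w_j(x)\Big\},$$
where all choices of signs are allowed.

Suppose $i<j$ and both $w_i(x)$ and $w_j(x)$ are nonzero. The level-$j$ square containing $x$ lies in a level-$i$ ring, and $x$ is at $\ell^\infty$-distance at least $49r_{j+1}$ from the boundary of this square. Hence $|w_i(x)|\ge49|w_j(x)|$. This gives the following separation property.

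> **(S)** If two choices of signs first differ, among the nonzero terms, at index $i$, then the two sums differ by at least $|w_i(x)|$.

A *$\Lambda\varphi$-selection* is a function $f$ on a compact set $E\subset[0,1]^2$ with $f(x)\in W(x)$ and $|f(x)-f(x')|\le\Lambda\varphi(|x-x'|)$.

**Lemma 2.** *There is $c=c(\Lambda)>0$ with the following property. Let $L_j\ge1$ be nondecreasing and put $h_j=ca_j/L_j$. Assume that for all $j\in I$,*
$$\sum_{i\in I,\ i\le j}\delta_i\le L_j,\qquad L(h_j)\le L_j .$$
*Then the domain of every $\Lambda\varphi$-selection satisfies $|E|\le C_\Lambda\big(\sum_{j\in I}\delta_j/L_j\big)^{-1/2}$.*

*Proof.* For a level-$j$ square $Q$, let $Y\subset\mathbb R^2\times\mathbb C$ be the graph over $R_Q$ of all sums $\sum_{i\le j}\pm w_i$.

In the interior of $Q$, each $w_i$ with $i<j$ either vanishes identically or has a continuous, nowhere zero branch. On $R_Q$ we have $|w_j|\ge a_j/8$. By (S), $Y$ is a disjoint union of connected double covers of $R_Q$, and we may take $a=a_j/8$ and $S=CL_j$ in Lemma 1.

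Define $s(x)$ by truncating at level $j$ a representation of $f(x)$ as a signed sum. The truncation error is at most $a_j/100$. For $|x-x'|<2h_j$ we get
$$|s(x)-s(x')|+2Sh_j\le\frac{a_j}{50}+C\Lambda L_jh_j<\frac{a_j}8,$$
provided $c$ is small. Apply Lemma 1. ∎

**Lemma 3.** *Assume (1). For every $\Lambda\ge1$ and $0<\eta<1$ there are a finite set $I$ and amplitudes with $\sum\delta_j^2\le\eta^2$ such that every $\Lambda\varphi$-selection has $|E|<\eta$.*

*Proof.* Put $L_j=\max\{\sqrt j,L(r_j^2)\}$. By (1), $\sum L(r_j^2)^{-2}=\infty$. Cauchy condensation then gives $\sum L_j^{-2}=\infty$, because
$$2^sL_{2^s}^{-2}=\min\{1,\,2^sL(r_{2^s}^2)^{-2}\}.$$
The indices with $L_j>j$ contribute only a finite amount to $\sum L_j^{-2}$.

Given $H\ge1$, we can therefore choose a finite set $I$, with $\min I$ as large as we wish, such that $L_j\le j$ on $I$ and $H\le\sum_IL_j^{-2}\le2H$. Put
$$\delta_j=\frac{\eta}{\sqrt{2H}\,L_j}.$$
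Then $\sum\delta_j^2\le\eta^2$, and so $\sum_{i\le j}\delta_i\le\sqrt j\le L_j$. If $\min I$ is large, then
$$h_j\ge \frac{c\eta\, r_{j+1}}{\sqrt{2H}\,j^2}\ge r_j^2,$$
so $L(h_j)\le L_j$. Finally, $\sum_I\delta_j/L_j\ge\eta\sqrt{H/2}$. For $H$ large, Lemma 2 gives the claim. ∎

### Shearing a polyhedral chain

For a compact set $K$, let $\theta_{\ell,\Lambda}(K)$ be the supremum of $|\ell\Gamma|$ over all $\varphi$-graphs $\Gamma\subset K$ over $\ell$ with constant $\Lambda$.

A strict bound $\theta_{\ell,\Lambda}(K)<\varepsilon$ persists on a small closed neighbourhood of $K$. Indeed, graphs $\Gamma_i$ with constant $\Lambda$ in shrinking neighbourhoods of $K$ subconverge in the Hausdorff metric to a graph $\Gamma\subset K$ with constant $\Lambda$. Along the subsequence, $\limsup|\ell\Gamma_i|\le|\ell\Gamma|$.

**Lemma 4.** *Assume (1) and $2\le k\le n-2$. Let $P$ be a polyhedral $k$-chain in $\mathbb R^n$, let $\ell:\mathbb R^n\to\mathbb R^2$ be a linear surjection, and let $\Lambda\ge1$ and $\varepsilon>0$. There is a polyhedral $k$-chain $P'$, supported within distance $\varepsilon$ of $\operatorname{spt}P$, with*
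$$\mathbf F(P'-P)<\varepsilon,\qquad \mathbf N(P')<\mathbf N(P)+\varepsilon,\qquad\theta_{\ell,\Lambda}(\operatorname{spt}P')<\varepsilon .$$
*If $\partial P=0$, then $\partial P'=0$.*

*Proof.* Call a $k$-simplex $\sigma$ of $P$ *relevant* if $\ell\sigma$ has nonempty interior. Its direction space then meets $\ker\ell$ in dimension $k-2\le\dim\ker\ell-2$. So a generic 2-plane in $\ker\ell$ meets each of these finitely many direction spaces only at $0$. Let $\iota$ be a real-linear isometry from $\mathbb C$ onto such a plane. For each relevant $\sigma$ choose an affine map $q_\sigma:\mathbb R^n\to\mathbb C$ with
$$q_\sigma|_\sigma=0,\qquad q_\sigma(z+\iota w)=q_\sigma(z)+w .$$

Apply Lemma 3 with a constant at least $\Lambda\max_\sigma\operatorname{Lip}q_\sigma$ and with a small $\eta$. The constants below do not depend on $\eta$. Consider the multivalued shear
$$\Phi(z)=z+\iota\sum_{j\in I}\pm w_j(\ell z).$$
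It moves points by at most $\eta$.

Subdivide $P$ so that on each cell every $\pm w_j\circ\ell$ is a pair of opposite affine functions. For a cell of any dimension, define $\Phi_\#$ as the average of its $2^{|I|}$ affine push-forwards. These unordered pairs restrict consistently to faces, so $\Phi_\#$ commutes with $\partial$. Put $P'=\Phi_\#P$.

The differentials of the affine maps have the form $\mathrm{Id}+B$, with $\operatorname{rank}B\le2$. By orthogonality of the signs, the average of $|B|^2$ is at most $C\eta^2$. Each Jacobian is at most $1+C(|B|+|B|^2)$. Applying this to $P$ and to $\partial P$ gives
$$\mathbf N(P')\le(1+C\eta)\mathbf N(P).$$
Averaging the straight-line homotopy formula gives $\mathbf F(P'-P)\le C\eta\,\mathbf N(P)$.

Let $\Gamma\subset\operatorname{spt}P'$ be a graph with constant $\Lambda$. It is covered by the compact sets $\Phi(\sigma)$, where $\sigma$ ranges over the original simplices of $P$. If $\sigma$ is not relevant, then $\ell\Phi(\sigma)=\ell\sigma$ is null. If $\sigma$ is relevant, then $\ell z\mapsto q_\sigma(z)$, for $z\in\Gamma\cap\Phi(\sigma)$, is a selection of $W$. By Lemma 3, its domain has measure less than $\eta$ in each unit square of the integer grid. Thus $|\ell\Gamma|\le C\eta$. Take $\eta$ small. ∎

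**Proof of Theorem B.** By [F, 4.2.24], $T_0$ can be approximated in flat norm by polyhedral chains, with arbitrarily small increases of $\mathbf N$ and of the support. So we may assume that $T_0$ is polyhedral.

List $\mathscr L$ as $(\ell_b)_{b\ge1}$, with each element occurring infinitely often. We construct polyhedral chains $T_b$ and compact neighbourhoods $K_b$ of their supports, with $K_1\supset K_2\supset\cdots$ and $K_1$ within distance $\varepsilon$ of $\operatorname{spt}T_0$. Obtain $T_b$ from $T_{b-1}$ by Lemma 4, with $\ell=\ell_b$ and $\Lambda=b$. Then choose $K_b$ so small that

* $\theta_{\ell_b,b}(K_b)<1/b$, and
* $K_b$ has a finite cover with $\sum(\operatorname{diam})^{k+1/b}<1/b$.

Also choose a smooth form $\omega_b$, of pointwise Euclidean norm at most $1$, with $T_b(\omega_b)>\mathbf M(T_b)-1/b$. Take the errors in Lemma 4 to have sum less than $\varepsilon$, and so small that all later steps together change the value on $\omega_b$ by at most $1/b$.

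The flat limit $T$ is normal and is supported in $\bigcap K_b$. This gives 1–3 and the statement about cycles.

Testing with $\omega_b$ shows that the Euclidean total variation of $T$ is at least $\limsup\mathbf M(T_b)$. So the total variations converge. Apply Reshetnyak's continuity theorem [AFP, Theorem 2.39] to the distance from the closed cone of simple $k$-vectors. Since each $T_b$ is simple, so is $T$. ∎

## 4. A selection lemma

Let $X$ be a complete separable metric space and let $\pi:X\to\mathbb R^k$ be Lipschitz. Let $\mu$ be a compactly supported finite signed measure with $\pi_\#|\mu|\ll\mathcal L^k$. Disintegrate it over the fibres of $\pi$:
$$\mu=\int\mu_x\,dx,\qquad|\mu|=\int|\mu_x|\,dx .$$

Let $\mathcal P_0=\{X\},\mathcal P_1,\dots$ be successively finer countable Borel partitions whose mesh tends to $0$. Their nonempty cells form a tree; cells of different levels count as different vertices.

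Fix a set $\mathcal G$ of cells, and a Borel set $Z$ of points all of whose cells lie in $\mathcal G$. Put
$$\Delta_j(h)=\sum_{i=1}^j\ \sum_{\substack{C\in\mathcal P_i\\ \operatorname{parent}(C)\in\mathcal G}}\int|\mu_{x+h}(C)-\mu_x(C)|\,dx .$$

**Lemma 5.** *Suppose that $h_j>0$ and that the averages of $\Delta_j$ over the balls $B(0,2h_j)$ have finite sum. Then $|\mu|\llcorner Z=\int\nu_t\,dP(t)$, where $\pi_\#\nu_t\ll\mathcal L^k$ and each $\nu_t$ is concentrated on countably many compact sets $\Gamma\subset Z$ with the following property:*

> **(T)** *For all sufficiently large $j$, any $z,z'\in\Gamma$ with $|\pi z-\pi z'|\le h_j$ lie in the same cell of $\mathcal P_j$.*

*Proof.* **Sampling.** Choose numbers $\epsilon(C)>0$ such that $\epsilon(X)=1$ and the value at each cell is the sum of the values at its children. Put
$$\alpha_x(C)=|\mu_x(C)|+\epsilon(C),\qquad\bar\alpha_x(A)=\sum_{C\text{ child of }A}\alpha_x(C)\ \ge\ \alpha_x(A).$$

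For each cell $A$ take an independent Poisson process on $\{\text{children of }A\}\times(0,\infty)^2$, with intensity counting measure times Lebesgue measure. The same processes are used for all $x$.

Define a random branch $C_0(x)=X,\ C_1(x),\dots$ as follows. If $C_{j-1}(x)=A$, consider the points $(C,u,t)$ of the process at $A$ with $u<\alpha_x(C)$. Take the one with least $t$ and set $C_j(x)=C$. The child $C$ is thus chosen with probability $\alpha_x(C)/\bar\alpha_x(A)$. The law $P_x$ of the branch satisfies
$$P_x(C_j)=\frac{\alpha_x(C_j)}{\alpha_x(X)}\prod_{i<j}\frac{\alpha_x(C_i)}{\bar\alpha_x(C_i)}\ \le\ \alpha_x(C_j), \tag{3}$$
where the $C_i$ are the ancestors of $C_j$.

**Absolute continuity.** Sending a point to its branch is an injective Borel map, so it identifies $X$ with a Borel set of branches. The numbers $\epsilon(C)$ define a probability measure on branches. Put $\omega_x=|\mu_x|+\epsilon$.

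The partitions generate the Borel sets, so $\sum_{C\in\mathcal P_j}\alpha_x(C)$ increases to the total mass of $\omega_x$. This has two consequences. First, the submartingale $\alpha_x(C_j)/\omega_x(C_j)\le1$ tends to $1$ along $\omega_x$-almost every branch. Second, by telescoping,
$$\int\sum_j\frac{\bar\alpha_x(C_j)-\alpha_x(C_j)}{\omega_x(C_j)}\,d\omega_x=\sum_A\big(\bar\alpha_x(A)-\alpha_x(A)\big)<\infty .$$
Hence the product in (3) has a positive limit almost everywhere, and so does $P_x(C_j)/\omega_x(C_j)$. The latter limit is $dP_x/d\omega_x$. Therefore $|\mu_x|\ll P_x$.

Restrict $x$ to a fixed ball containing $\pi(\operatorname{spt}\mu)$. Set $g(x)=z$ if the chosen branch is that of a point $z\in Z\cap\pi^{-1}(x)$, and leave $g(x)$ undefined otherwise. The construction is jointly measurable. The random measure $\gamma=g_\#(\mathcal L^k\llcorner\operatorname{dom}g)$ satisfies $|\mu|\llcorner Z\ll\mathbb E\gamma$. By the Radon–Nikodym theorem,
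$$|\mu|\llcorner Z=\mathbb E(\vartheta\gamma)$$
for a Borel function $\vartheta\ge0$.

**Regularity.** Suppose the branches for $x$ and $x'$ both reach $A$. They choose the same child if the first Poisson point eligible for either is eligible for both. So they separate at $A$ with conditional probability at most
$$\frac{\sum_C|\alpha_x(C)-\alpha_{x'}(C)|}{\sum_C\max\{\alpha_x(C),\alpha_{x'}(C)\}}\le\frac{\sum_C|\mu_x(C)-\mu_{x'}(C)|}{\alpha_x(A)} ,$$
where the sums run over the children of $A$. Together with (3), this gives
$$\int\mathbb P\big(x\in\operatorname{dom}g,\ C_j(x)\ne C_j(x+h)\big)\,dx\le\Delta_j(h).$$

By Fubini's theorem, almost surely and for almost every $x\in\operatorname{dom}g$, the proportion of $x'\in B(x,2h_j)$ with $C_j(x')\ne C_j(x)$ tends to $0$.

Let $E_l$ be the set of $x\in\operatorname{dom}g$ for which this proportion is less than $2^{-k-2}$ for all $j\ge l$. If $x,x'\in E_l$, $j\ge l$ and $|x-x'|\le h_j$, then both balls contain $B(x,h_j)$. Some point of $B(x,h_j)$ therefore agrees with both $x$ and $x'$, so $C_j(x)=C_j(x')$.

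By Lusin's theorem, each $E_l$ is covered up to a null set by countably many compact subsets on which $g$ is continuous. Their images are the required sets $\Gamma$. ∎

**Proof of Theorem A(b).** Put $\mu=T\llcorner d\pi$. We use three facts from [AK, §§3, 5].

* We have $\pi_\#|\mu|\ll\mathcal L^k$.
* If $T\llcorner C$ is normal, then $x\mapsto\mu_x(C)$, which represents $\pi_\#(T\llcorner C)$, is a BV function with variation $\lesssim\mathbf M(\partial(T\llcorner C))$.
* If $R$ is normal, then for almost every $t$, splitting $R$ along $B(z,t)$ gives two normal currents. The total boundary mass increases by at most twice the mass of the slice. The slice masses have integral at most $\|R\|(B(z,2r))$ over $r<t<2r$.

To pass from $\mathcal P_{j-1}$ to $\mathcal P_j$, take a maximal $2^{-j}$-separated set in $X$. For each of its points $z$ in turn, split all current cells along one ball $B(z,t)$ with $2^{-j}<t<2^{1-j}$. By the third fact, $t$ can be chosen so that the total boundary mass increases by $\lesssim2^j\|T\|(B(z,2^{1-j}))$.

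These balls have bounded overlap because $X$ is doubling. Thus the cells of $\mathcal P_j$ have diameter at most $2^{2-j}$, and
$$\sum_{C\in\mathcal P_j}\mathbf M(\partial(T\llcorner C))\lesssim2^j .$$
With $\mathcal G$ the set of all cells and $Z=X$, the second fact gives $\Delta_j(h)\lesssim2^j|h|$.

Define $h_j$ by $\varphi(h_j)=2^{-j}$. Then $h_{j+1}\le h_j/2$, so
$$2^{j-1}h_j\le\int_{h_{j+1}}^{h_j}\frac{dr}{\varphi(r)} .$$
Hence Lemma 5 applies. If $\Gamma$ satisfies (T) and $h_{j+1}<|\pi z-\pi z'|\le h_j$ with $j$ large, then
$$d(z,z')\le2^{2-j}\le8\varphi(|\pi z-\pi z'|).$$
Property (T) also makes $\pi$ injective on $\Gamma$. Since $\Gamma$ is bounded, it is a $\varphi$-graph. ∎

## 5. Decomposition in Euclidean space

We improve the estimate $\Delta_j(h)\lesssim2^j|h|$ by tilting the walls of each cell to follow the average direction of $T$. The flux through the walls is then controlled by martingale increments.

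Write $\mathbb R^n=\mathbb R^k_x\times\mathbb R^m_y$, $\pi(x,y)=x$, $\lambda=\|T\|$ and $\mu=T\llcorner dx$. Let $J$ be the $m\times k$ matrix of measures whose $(a,i)$ entry is obtained from $T\llcorner dx$ by replacing $dx_i$ with $dy_a$. Write $J_i$ for its columns. The definition of $\partial T$ gives
$$\partial_{x_i}\mu+\operatorname{div}_yJ_i=\sigma_i,\qquad i=1,\dots,k, \tag{4}$$
where the finite measures $\sigma_i$ are, up to sign, components of $\partial T$. As above, $\pi_\#|\mu|\ll\mathcal L^k$. Where $d\mu/d\lambda\neq0$, put
$$v=\frac{dJ/d\lambda}{d\mu/d\lambda}.$$
If $\vec T(z)$ is also simple, its plane is the graph of $v(z)$.

### Tilted random partitions

Fix an integer $\Theta\ge1$. Choose a nonincreasing sequence of powers of two $b_j\asymp j^42^{-j}$, $j\ge1$. Let $u_0\in[0,b_1)^k$ and $u_1,u_2,\dots\in[0,1)^m$ be independent and uniformly distributed. Let $\mathcal D_j$ be the grid of half-open cubes of side $b_j$ in $\mathbb R^k$, translated by $u_0$.

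Call a cell $A$ *tame* if $\mu(A)\ne0$ and $|J(A)|\le\Theta|\mu(A)|$. Its *slope* is $p_A=J(A)/\mu(A)$ if it is tame, and $p_A=0$ otherwise. Start from $\mathcal P_0=\{\mathbb R^n\}$. The children of $A\in\mathcal P_{j-1}$ are the nonempty sets
$$A\cap\big\{(x,y):\ x\in Q,\ \ y-p_Ax\in2^{-j}(u_j+\zeta+[0,1)^m)\big\},\qquad Q\in\mathcal D_j,\ \zeta\in\mathbb Z^m .$$

Fix also an integer $l_0\ge1$. Let $\mathcal G$ consist of the cells all of whose ancestors of level at least $l_0$, including the cell itself, are tame. Implicit constants may now depend on $n$, $T$, $\Theta$ and $l_0$. Expectations refer to the shifts $u_j$.

Cells of $\mathcal P_j$ have diameter $\lesssim b_j$. Conditioning successively on the earlier shifts gives, for fixed $z$ and $t$,
$$\mathbb P\big(B(z,t)\text{ is not contained in one cell of }\mathcal P_j\big)\lesssim\frac t{b_j}+\sum_{l\le j}2^lt\lesssim2^jt. \tag{5}$$

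Let $\tau_i$ be the conditional expectation of $\vec T$ on $\mathcal P_i$ with respect to $\lambda$. For large $j$ put
$$\kappa_j=\lceil16\log_2j\rceil,\qquad d_j^2=\mathbb E\,\|\tau_{j+\kappa_j}-\tau_{j-\kappa_j}\|^2_{L^2(\lambda)} .$$

**Proposition 6.** *For all large $j$ and all $h\in\mathbb R^k$,*
$$\mathbb E\,\Delta_j(h)\lesssim j^{-3}+2^j|h|\,(d_j+j^{-3}).$$

*Proof.* Put $\rho=j^{-8}2^{-j}$. A superscript $\rho$ denotes convolution with a standard radial mollifier $\eta_\rho$ on $\mathbb R^n$.

**Step 1: smoothing.** The Dirac mass at $0$, minus $\eta_\rho$, is the divergence of a radial field $K$ supported in $B(0,\rho)$ with $|K(z)|\lesssim|z|^{1-n}$. In particular $\|K\|_1\lesssim\rho$. Convolve with $\mu$ and use (4) to eliminate the $x$-derivatives. This gives
$$\mu-\mu^\rho=\operatorname{div}_yG+H,\qquad\|G\|_{L^1}+\|H\|_{L^1}\lesssim\rho .$$
For almost every $x$, the same identity holds in the fibre over $x$ for $\nu_x=\mu_x-\mu_x^\rho$.

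Put $t=j^{-4}2^{-j}$ and test the fibre identity with the $(2/t)$-Lipschitz function
$$\sum_{C\in\mathcal P_j}\operatorname{sgn}\nu_x(C)\,\min\{1,\operatorname{dist}(\cdot,\mathbb R^n\setminus C)/t\}.$$
We obtain
$$\sum_{C\in\mathcal P_j}|\nu_x(C)|\le\frac2t\|G(x,\cdot)\|_1+\|H(x,\cdot)\|_1+|\nu_x|\{z:B(z,t)\text{ is cut by }\mathcal P_j\}.$$
By (5),
$$\mathbb E\int\sum_{C\in\mathcal P_j}|\nu_x(C)|\,dx\lesssim\rho/t+2^jt\lesssim j^{-4}.$$
The corresponding sums for coarser partitions are no larger. So replacing $\mu$ by $\mu^\rho$ in $\Delta_j(h)$, with the partitions unchanged, costs $O(j^{-3})$ in expectation.

**Step 2: flux through the walls.** The points $x$ and $x+h$ lie in different cubes of $\mathcal D_j$ with probability $\lesssim|h|/b_j$. Such points contribute $\lesssim j|h|/b_j\lesssim2^j|h|j^{-3}$.

Otherwise the segment $x+sh$, $0\le s\le1$, stays in one cube. For a cell $C$ of level $i\le j$, the slices of $C$ along this segment are boxes, possibly empty, whose endpoints are piecewise linear in $s$. For almost every $s$, each face lies on a wall introduced at some level $l\le i$ and moves with that wall. The wall has velocity $p_Ah$, where $A\in\mathcal P_{l-1}$ is the ancestor of $C$.

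Differentiate $\mu^\rho_{x+sh}(C)$ in $s$, and use (4) and the divergence theorem. A face contributes at most $|h|\int|J^\rho-p_A\mu^\rho|\,d\mathcal H^{m-1}$, with the integral taken over the face. The interior contributes at most $|h|\int|\sigma^\rho|\,dy$, with the integral taken over the box. For fixed $i$, almost every point of a wall belongs to at most two faces.

The cell $A$, its slope, and its membership in $\mathcal G$ are determined by $u_0,\dots,u_{l-1}$. Averaging over $u_l$ turns the integral over the level-$l$ walls in a slice of $A$ into $m2^l$ times the integral over that slice. Summing over $i\le j$, we obtain
$$\mathbb E\Delta_j(h)\lesssim j^{-3}+2^j|h|j^{-3}+|h|\sum_{l=1}^j(j-l+1)\,2^le_l, \tag{6}$$
where
$$e_l=\mathbb E\sum_{A\in\mathcal G\cap\mathcal P_{l-1}}\int_A|J^\rho-p_A\mu^\rho|\,d\mathcal L^n .$$
Since the slopes are bounded, $e_l\lesssim1$. Hence the terms of (6) with $l\le j-\kappa_j$ contribute $\lesssim2^j|h|j^{-3}$.

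**Step 3: comparison with the martingale.** Let $j-\kappa_j<l\le j$, with $j$ so large that $j-\kappa_j\ge l_0$. Every $A\in\mathcal G\cap\mathcal P_{l-1}$ is then tame. The measure $\chi_A=J-p_A\mu$ satisfies $|\chi_A|\lesssim\lambda$ and $\chi_A(A)=0$.

Split $\chi_A$ into its restrictions to $A$ and to the complement of $A$. After convolution, the second parts contribute to $e_l$ at most a constant times
$$\mathbb E\,\lambda\{z:B(z,\rho)\text{ is cut by }\mathcal P_{l-1}\}\lesssim j^{-8}.$$

For the first parts, subdivide $A$ into cells $C\in\mathcal P_{j+\kappa_j}$. Their diameters are $\lesssim j^{-4}\rho$, and $\|\nabla\eta_\rho\|_1\lesssim1/\rho$. Therefore
$$\|(\chi_A\llcorner C)*\eta_\rho\|_1\lesssim|\chi_A(C)|+j^{-4}\lambda(C).$$
The density $d\chi_A/d\lambda$ is a linear function of $\vec T$ with bounded coefficients. This linear function vanishes at the value of $\tau_{l-1}$ on $A$, because $\chi_A(A)=0$. Hence
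$$|\chi_A(C)|\lesssim\int_C|\tau_{j+\kappa_j}-\tau_{l-1}|\,d\lambda .$$
Sum over $C$ and $A$. Cauchy–Schwarz and the orthogonality of martingale increments give $e_l\lesssim d_j+j^{-4}$. Insert this into (6). ∎

### Proof of Theorem C

The numbers $c_i=\mathbb E\|\tau_i-\tau_{i-1}\|_2^2$ have finite sum, and
$$d_j^2=\sum_{j-\kappa_j<i\le j+\kappa_j}c_i .$$
Each $c_i$ occurs for $O(\log i)$ values of $j$, all comparable to $i$. Hence $\sum d_j^2/\log j<\infty$.

Put $L_j=L(2^{-j})$ and $h_j=2^{-j}/L_j$. By (2), $\sum(\log j)/L_j^2<\infty$. Cauchy–Schwarz gives $\sum d_j/L_j<\infty$. By Proposition 6, for almost every choice of shifts the summability hypothesis of Lemma 5 holds for all $l_0$ simultaneously. Fix such shifts.

Let $Z_{l_0}$ be the set of points $z$ such that $v(z)$ is defined, all cells containing $z$ of level at least $l_0$ are tame, and their slopes converge to $v(z)$. By martingale convergence, these sets cover $|\mu|$-almost all of $\{|v|<\Theta\}$.

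Apply Lemma 5 with $Z=Z_{l_0}$. Let $\Gamma$ be one of the resulting sets, and let $z=(x,y)$ and $z'=(x',y')$ belong to $\Gamma$. Suppose $h_{j+1}<|x-x'|\le h_j$ with $j$ large. Let $A\in\mathcal P_{j-1}$ be the cell containing $z$. By (T),
$$|y'-y-p_A(x'-x)|\le\sqrt m\,2^{-j}. \tag{7}$$
Moreover,
$$2^{-j}=2h_{j+1}L_{j+1}\le2\varphi(h_{j+1})\le2\varphi(|x-x'|).$$
Since $|p_A|\le\Theta$, the set $\Gamma$ is a $\varphi$-graph. Letting $l_0$ and $\Theta$ range over the positive integers completes the proof. ∎

### Proof of Theorem D(a)

Apply the smoothness assumption with $r=2^{-i/2}$. For every choice of shifts,
$$\|\vec T-\tau_i\|_2\lesssim i^{-q}+2^{i/2}b_i\lesssim i^{-q}.$$
Consequently
$$\sum_{2^s\le j<2^{s+1}}d_j^2\lesssim s\,2^{-2qs}.$$
Choose $0<\varepsilon<\min\{1,q-1/2\}$. Cauchy–Schwarz on each dyadic block gives $\sum j^\varepsilon d_j<\infty$.

We can therefore repeat the preceding proof with $h_j=j^\varepsilon2^{-j}$, keeping in $Z_{l_0}$ only points where $\vec T$ is simple. The right side of (7) is now $o(|x-x'|)$, and $p_A\to v(z)$. Thus each $\Gamma$ is a Lipschitz graph whose tangent plane is almost everywhere the plane of $\vec T$.

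Combining all coordinate projections, we obtain $\|T\|=\int\nu_t\,dP(t)$, where each $\nu_t$ is a $k$-rectifiable measure tangent to $\vec T$. Put $R_t=\vec T\nu_t$. ∎

## 6. Proof of Theorem D(b)

First let $k=2$ and $n=4$. Use the function $W$ of §3 with $I=\{1,2,\dots\}$ and $\delta_j=1/j$. Let
$$K=\{(x,w):x\in[0,1]^2,\ w\in W(x)\}.$$
Apply Lemma 2 with $\varphi(r)=r$ and $L_j=1+\log j$. Since $\sum\delta_j/L_j=\infty$, the compact set $K$ contains no Lipschitz graph over a set of positive measure in the $x$-plane. It follows that $(R\llcorner dx)(K)=0$ for every rectifiable 2-current $R$.

**The current.** Choose Borel branches $w_j$ that are affine on the open triangles, and independent uniform signs $\epsilon_j$. Put
$$F_\epsilon=\sum_j\epsilon_jw_j,\qquad V=\sum_j\epsilon_jDw_j,\qquad\xi(V)=(e_1,Ve_1)\wedge(e_2,Ve_2).$$
By Khintchine's inequality, the partial sums $V^j$ converge to $V$ in every $L^p$ of the signs, $p<\infty$, with error $O(j^{-1/2})$, uniformly for almost every $x$. Define
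$$T(\omega)=\int_{[0,1]^2}\mathbb E\,\big\langle\omega(x,F_\epsilon(x)),\xi(V(x))\big\rangle\,dx .$$

This current has finite mass. It is the weak limit of the averaged graphs of the finite sums, all of which have boundary $\partial[\![0,1]\!]^2$. So $T$ is normal and supported in $K$.

By (S), the point $(x,F_\epsilon(x))$ determines $V(x)$ for almost every $x$. Hence $T$ is simple. Since $(T\llcorner dx)(K)=1$, it is not an integral of rectifiable currents with integrable masses.

**Smoothness.** Let $X_j$ be the set of points of the unit square at distance at least $r_j^2$ from all edges of triangles of levels at most $j$. These edges have total length $O(1/r_j)$, so the complement of $X_j$ has measure $O(r_j)$. On $X_j$, every nonzero $w_i$ with $i\le j$ satisfies $|w_i|\ge r_j^2/(2j)$.

Suppose that $x,x'\in X_j$, and that $(x,F_\epsilon(x))$ and $(x',F_{\epsilon'}(x'))$ are within distance $r_j^3$. Continue each branch $\epsilon'_iw_i$ along the segment from $x'$ to $x$, obtaining signs $\epsilon''$. Then
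$$|F_{\epsilon''}(x)-F_\epsilon(x)|\le r_j^3+\sum_i\min\{Cr_j^3,\,2r_{i+1}\}\lesssim jr_j^3 .$$
For large $j$, property (S) forces $\epsilon_i''=\epsilon_i$ whenever $i\le j$ and $w_i(x)\ne0$. The segment crosses no edge of level at most $j$, so $V^j$ takes the same value at the two points.

Thus $\xi(V^j)/|\xi(V^j)|$ is a well-defined $2r_j^{-3}$-Lipschitz field on the part of $K$ above $X_j$. By Kirszbraun's theorem it extends to a field $\xi_j$ on $\mathbb R^4$ with the same Lipschitz constant and with $|\xi_j|\le1$. The map $V\mapsto\xi(V)/|\xi(V)|$ is Lipschitz, so the moment bounds give
$$\|\vec T-\xi_j\|_{L^2(\|T\|)}^2\lesssim r_j+\int\mathbb E\big(|\xi(V)|\,|V-V^j|^2\big)\,dx\lesssim\frac1j .$$
Since $\log(2r_j^{-3})\asymp j$, the current has logarithmic smoothness $1/2$.

For general $k$ and $n$, take the product with $[\![0,1]\!]^{k-2}$ and include $\mathbb R^{k+2}$ in $\mathbb R^n$. Simplicity and smoothness are preserved. By Fubini's theorem, the support contains no Lipschitz graph over a positive-measure subset of the base $k$-plane, so the same obstruction applies. ∎
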